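\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\mathrm{out}}
\newcommand{\mdl}{\mathrm{mod}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\EH}{\mathrm{EH}}
\newcommand{\Pc}{\mathsf{P}}
\newcommand{\til}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
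\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Ramified Higgs Fields and Torsion-Free $G_2$-Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact torsion-free $G_2$-orbifold with $A_1$ singularities along a three-manifold $Q$. We prove that a harmonic cameral cover of $Q$ with simple ramification along a link determines a smoothing of $M$ that carries torsion-free $G_2$-structures. Near the link the metrics are modeled on the exotic Calabi--Yau metric on $\C^3$. Earlier resolution theorems required the cover to be unramified. Combined with a gluing theorem of Yan, our result shows that $M$ can be smoothed as soon as $Q$ carries a harmonic one-form with nondegenerate zeros, whereas the theorem of Joyce and Karigiannis needs one with no zeros.
\end{abstract}

\tableofcontents

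\section{Introduction}

In \cite{barbosa}, Barbosa smoothed a family of ADE singularities over a closed three-manifold $Q$ using a commuting Higgs field $\theta$ that solves the equations of Pantev and Wijnholt \cite{pw}. The new fibers are ALE spaces whose periods are the eigenvalues of $\theta$, so the smoothing depends only on the cameral cover of $\theta$. His main theorem gives a \emph{closed} $G_2$-structure over the locus where the cover is \emph{unramified}. For harmonic $\theta$, this structure is co-closed in the adiabatic limit of Donaldson \cite{donaldson}.

Two questions remain. Can the structure be made torsion-free? And does it extend over the ramification locus?

The first question has been answered for unramified covers, when $Q$ is the singular set of a compact torsion-free $G_2$-orbifold. Joyce and Karigiannis \cite{jk} treat type $A_1$, and Majewski \cite{majewski} treats general ADE type under an additional cohomological condition. Absence of ramification is a severe restriction. In type $A_1$ it says that $\theta$ is a nowhere vanishing harmonic one-form, possibly twisted by a sign, so that $Q$ or a double cover fibers over the circle. Even then such forms are hard to find \cite{cps}.

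For ramification along a link, Donaldson's picture \cite{donaldson} predicts a smooth total space with nodal fibers over the link. The expected transverse model is the Calabi--Yau metric on $\C^3$ of Li \cite{li1}, Conlon--Rochon \cite{cr} and Sz\'ekelyhidi \cite{sz}. Li \cite{li2} carried out the corresponding gluing for K3-fibered Calabi--Yau threefolds, and Yan \cite{yan2} proposed using this metric to resolve $G_2$-orbifolds. To our knowledge the $G_2$ statement has remained conjectural. In this paper we prove it in type $A_1$.

In that case the Cartan subalgebra is $\R$ and the Weyl group is $\{\pm1\}$. Harmonic cameral sections with simple ramification are then the following objects, studied in \cite{donaldson2}.

\begin{definition}\label{def}
A \emph{nondegenerate $\Z_2$-harmonic one-form} on a closed oriented Riemannian three-manifold $Q$ consists of a smooth link $K\subset Q$, possibly empty, a flat Euclidean line bundle $\cI\to Q\setminus K$ with holonomy $-1$ on each meridian, and a closed and co-closed form $\theta\in\Omega^1(Q\setminus K,\cI)$. In Fermi coordinates $(y,z)\in\R\times\C$ along $K$ we require
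\begin{equation}\label{expansion}
\theta=dh,\qquad h=\Re\big(B(y)z^{3/2}\big)+O(|z|^{5/2}),
\end{equation}
with $B$ smooth and nowhere zero. Zeros of $\theta$ in $Q\setminus K$ are called \emph{ordinary}, and an ordinary zero is \emph{regular} if $\nabla\theta$ is invertible there. The \emph{cameral cover} $\til Q\to Q$ is the double cover defined by $\cI$, branched along $K$.
\end{definition}

We can now state our main result.

\begin{theorem}\label{main}
Let $(M,\varphi)$ be a compact connected torsion-free $G_2$-orbifold whose singular set is a closed three-manifold $Q$, along which $M$ is modeled on $\R^3\times\C^2/\{\pm1\}$. Let $\theta$ be a nondegenerate $\Z_2$-harmonic one-form on $Q$ without ordinary zeros.

Then there is a compact smooth $7$-manifold $M_\theta$ with torsion-free $G_2$-structures $\til\varphi_\eps$, for all small $\eps>0$, with the following properties:
\begin{enumerate}
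\item There is a map $\pi:M_\theta\to M$ whose fibers are two-spheres over $Q\setminus K$ and points elsewhere. We have $\pi_1(M_\theta)\cong\pi_1(M)$ and
\[ b^k(M_\theta)=b^k(M)+b^{k-2}(\til Q)-b^{k-2}(Q). \]
In particular the holonomy is all of $G_2$ when $\pi_1(M)$ is finite.
\item As $\eps\to0$, $(M_\theta,\til\varphi_\eps)$ converges to $(M,\varphi)$ in the Gromov--Hausdorff sense, and in $C^1$ on compact subsets of $M\setminus Q$.
\item Magnified by $\eps^{-1}$ over $x\in Q\setminus K$, it converges to the product of $\R^3$ and the Eguchi--Hanson space with parameter $\theta(x)$. Magnified by $\eps^{-4/3}$ over $x\in K$, it converges to the product of $\R$ and $\C^3$ with a multiple of Li's metric.
\end{enumerate}
\end{theorem}

Here $\pi_1(M)$ is the fundamental group of the underlying space. The case $K=\emptyset$ is the theorem of \cite{jk}. Yan \cite{yan1,yan2} showed that a regular zero can be traded for a small circle of branch points, with this application in view. His result and Theorem \ref{main} give:

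\begin{corollary}\label{cor}
Let $(M,\varphi)$ be as above. Suppose that $Q$ carries a nondegenerate $\Z_2$-harmonic one-form whose ordinary zeros are all regular, for instance an untwisted harmonic one-form with nondegenerate zeros. Then $M$ is a Gromov--Hausdorff limit of compact smooth torsion-free $G_2$-manifolds with fundamental group $\pi_1(M)$.
\end{corollary}

These results do not cover everything considered in \cite{barbosa}. We treat only type $A_1$, we work inside a compact orbifold as in \cite{jk}, and we do not claim that the fibers are exactly coassociative for $\til\varphi_\eps$.

The proof rests on two ideas. The first is to write down the structure over $Q\setminus K$ directly from the hyperk\"ahler quotient. The quotient is also used for adiabatic models in \cite{majewski,lm}. We add an explicit closed extension of the fiber volume form, and obtain a closed three-form and a closed four-form which are Hodge dual up to second order. Homogeneity then gives estimates that are uniform near $K$.

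The second idea concerns the analysis. The curvature scale at $K$ is $t=\eps^{4/3}$. Joyce's existence theorem, in the form used in \cite{jk}, needs an error of $L^2$-norm well below $t^{7/2}$, and our bound is only $t^3|\log t|$. We replace the $L^2$-norm by a Morrey norm centered on $K$. On $\R\times\C^3$, we show that the energy of a closed and co-closed three-form decays with the radius at a rate $1+2\delta>1$. The exponent $1$ comes from translation along the link and recovers the missing factor $t^{1/2}$. The gain $\delta$ comes from a Poincar\'e inequality for forms on $\C^3$ and absorbs the logarithm. In particular, the link never has to be moved.

Section \ref{sec:outer} constructs the approximate solution away from $K$, and section \ref{sec:inner} extends it across $K$. Section \ref{sec:torsion} proves the Morrey estimate and Theorem \ref{main}. Section \ref{sec:ex} contains the proof of Corollary \ref{cor} and an example, and section \ref{sec:future} lists open problems.

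\medskip
\noindent\textbf{Conventions.} For a positive three-form $\phi$ we put $\Theta(\phi)=*_\phi\phi$. The constants in $\lesssim$ and $\approx$ are independent of $\eps$ and of the large parameters $\sigma$ and $\Lambda$ below. Each space comes with a local scale $s$, and from now on $\alpha=O(f)$ means $|\nabla^k\alpha|\lesssim fs^{-k}$ for each $k\ge0$. A $G_2$-structure has \emph{bounded geometry at scale $s$} if, after magnification by $s(x)^{-1}$, it is uniformly positive with uniformly bounded derivatives in a coordinate ball of fixed size around each point $x$.

\section{ALE Fibrations away from the Ramification Locus}\label{sec:outer}

\subsection{The Universal Eguchi--Hanson Family}

Let $V=\C^2$, with $\omega_1=\frac i2\sum du_k\wedge d\bar u_k$ and $\omega_2-i\omega_3=du_1\wedge du_2$. Write $\omega_i=\langle J_i\cdot,\cdot\rangle$. The indices $(i,j,k)$ will always be in cyclic order, so that $J_jJ_k=-J_i$. The standard $G_2$-structure on $\R^3\oplus V$ and its dual are
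\[ e^{123}+\sum e^i\wedge\omega_i,\qquad \tfrac12\omega_1^2+\sum *e^i\wedge\omega_i, \]
where $*e^i=e^j\wedge e^k$. The subgroup of $G_2$ preserving the splitting is $SO(4)$.

We recall the quotient construction \cite{kronheimer}; compare \cite[\S2.1]{lm}. Let $Y=V\oplus V$, with points $w=(u,v)$ and Euler field $\cE$. We keep the notation $\omega_i,J_i$ on $Y$. The group $SO(2)$ acts with generator $\xi=(-v,u)$. We call $(u,v)\mapsto(u,-v)$ \emph{the reflection}. Put
\[ N=|w|^2,\qquad \mu_i=\omega_i(u,v),\qquad A=N^{-1}\langle\xi,\cdot\rangle, \]
so that $\iota_\xi\omega_i=d\mu_i$. The cone $\cC=(Y\setminus0)/SO(2)$ comes with a submersion $\mu:\cC\to\R^3$. Its fiber over $\zeta\neq0$ is the Eguchi--Hanson space $\EH_\zeta$, and its fiber over $0$ is $(V\setminus0)/\pm1$.

Every orbit has a representative with $u\perp v$ and $|u|\ge|v|$, and we set $r=|u|$. The orbits with $|u|=|v|$ form the exceptional spheres. Their complement has the chart
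\begin{equation}\label{chart}
(\zeta,\pm u)\longmapsto\Big[u,\ r^{-2}\sum\zeta_iJ_iu\Big],\qquad r^2>|\zeta|,
\end{equation}
in which $\mu=\zeta$. Everywhere on $\cC$ we have $N=r^2+|\mu|^2r^{-2}\approx r^2$.

The vertical bundle $\cV$ of $\mu$ is the orthogonal complement of $\xi,J_1\xi,J_2\xi,J_3\xi$. Let $\varpi_i$ be $\omega_i|_\cV$, extended by zero on $\cV^\perp$, and let $\nu=\frac12\varpi_1^2$. Evaluating on $\xi$ and the $J_l\xi$ gives
\begin{equation}\label{decomp}
\omega_i+d\mu_i\wedge A=\varpi_i-N^{-1}d\mu_j\wedge d\mu_k .
\end{equation}
A form on $\cC$ has \emph{type} $(p,q)$ if it has $p$ factors $d\mu_l$ and $q$ factors in $\cV^*$. We call $p$ its \emph{horizontal degree}.

\begin{lemma}\label{xi}
There is a three-form $\Xi$ on $\cC$, invariant under $SO(4)$ and the reflection and homogeneous of degree $4$, such that $d\Xi-\nu$ has horizontal degree at least $2$.
\end{lemma}

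\begin{proof}
By \eqref{decomp}, $d\varpi_i$ has no $(0,3)$ part, and its $(1,2)$ part is $-d\mu_i\wedge dA|_\cV$. The form $dA|_\cV$ is invariant under all $J_l$, since the circle action commutes with them. Hence $dA|_\cV\wedge\varpi_1=0$ and $d\nu$ has no $(1,4)$ part.

The horizontal lift of $\partial/\partial\mu_j$ is $X_j=N^{-1}J_j\xi$. Since $[J_j\xi,J_k\xi]=-2J_iw$, the vertical part of $[X_j,X_k]$ is that of $J_i\nabla(N^{-1})$. Thus on vertical vectors
\[ \iota_{X_k}\iota_{X_j}d\nu=-\iota_{[X_j,X_k]}\nu=\varpi_i\wedge d(N^{-1}). \]
It follows that
\[ \Psi=\nu-N^{-1}\sum d\mu_j\wedge d\mu_k\wedge\varpi_i \]
has exterior derivative of type $(3,2)$. The form $\Psi$ is invariant and homogeneous of degree $4$. For $\Xi=\frac14\iota_\cE\Psi$, Cartan's formula gives $d\Xi=\Psi-\frac14\iota_\cE d\Psi$, which has the required shape.
\end{proof}

\subsection{Closed Forms from Harmonic Sections}

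Let $(M,\varphi)$ be as in Theorem \ref{main}. Locally $Q$ is the fixed set of an involution of a smooth $G_2$-manifold, so it is totally geodesic and associative. The adapted frames along $Q$ form a principal $SO(4)/\pm1$-bundle, with a connection induced by the Levi-Civita connection. The normal exponential map identifies a neighborhood of $Q$ with a neighborhood of the zero section in the associated $V/\pm1$-bundle.

Let the holonomy of $\cI$ act by the reflection. We obtain a bundle over $Q\setminus K$ with fiber $\cC$, carrying a connection and a metric, on which $\mu$ takes values in $T^*Q\otimes\cI$. Equivariant forms on the fiber are extended by zero on horizontal vectors. The exterior derivative of the extension of $\alpha$ is the extension of $d\alpha$ plus a term $R\cdot\alpha$. This term is the contraction of $\alpha$ with the curvature, a two-form on $Q$ with values in linear vector fields. The same applies to the locally defined bundle with fiber $Y$.

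For $\zeta\in\Omega^1(Q\setminus K,\cI)$ let $\cN_\zeta=\{\mu=\zeta\}$. On this $7$-manifold the extension of $d\mu_i$ restricts to the one-form $\nabla\zeta_i$ on $Q$. In an orthonormal coframe $e^i$ of $Q$ we have the positive form
\[ \varphi^\flat_\zeta=\vol_Q+\sum e^i\wedge\varpi_i,\qquad\Theta(\varphi^\flat_\zeta)=\nu+\sum*e^i\wedge\varpi_i . \]
Let $\lambda_i=\frac12\iota_\cE\omega_i$, so that $d\lambda_i=\omega_i$ on $Y$. On the circle bundle over $\cN_\zeta$, define
\[ \tau_\zeta=-\sum e^i\wedge\lambda_i,\quad \tau'_\zeta=\Xi+\sum*e^i\wedge\lambda_i,\qquad
\varphi_\zeta=\vol_Q+d\tau_\zeta,\quad\psi_\zeta=d\tau'_\zeta . \]
The curvature terms in $\varphi_\zeta$ and $\psi_\zeta$ are $a_\zeta=\sum e^i\wedge R\cdot\lambda_i$ and $a'_\zeta=R\cdot\Xi$. Both descend to $\cN_\zeta$.

\begin{lemma}\label{adiabatic}
If $d\zeta=0$ and $d*\zeta=0$, then $\varphi_\zeta$ and $\psi_\zeta$ descend to closed forms on $\cN_\zeta$. Where $|\nabla\zeta|\lesssim r$, we have $|a_\zeta|+|a'_\zeta|\lesssim r^2$ and
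\[ |\varphi_\zeta-\varphi_\zeta^\flat-a_\zeta|+|\psi_\zeta-\Theta(\varphi^\flat_\zeta)-a'_\zeta|\lesssim|\nabla\zeta|^2r^{-2}. \]
\end{lemma}

\begin{proof}
Substitute \eqref{decomp}. The terms containing $A$ have coefficients $\sum e^i\wedge\nabla\zeta_i=-d\zeta$ and $\sum*e^i\wedge\nabla\zeta_i=d*\zeta$, so they vanish. By \eqref{decomp} and Lemma \ref{xi}, the remainders come from bounded homogeneous forms on $\cC$ of horizontal degree at least $2$. Finally, the unit covector $N^{-1/2}d\mu_i$ restricts to $N^{-1/2}\nabla\zeta_i$.
\end{proof}

Taking $\zeta=0$ gives forms $\varphi_0^\flat,\varphi_0,\psi_0$ on the normal bundle of all of $Q$. Transport an adapted coframe along the normal geodesics. Since $Q$ is totally geodesic, the result agrees up to $O(r^2)$ with the coframe defined by the normal connection. Since $\varphi$ is parallel, $\varphi=\varphi_0^\flat+O(r^2)$. Radial integration now gives forms $\beta,\beta'=O(r^3)$, at scale $r$, with
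\begin{equation}\label{beta}
\varphi=\varphi_0+d\beta,\qquad\Theta(\varphi)=\psi_0+d\beta' .
\end{equation}

\subsection{Gluing to the Orbifold}

Let $\rho$ be a smooth positive function on $Q\setminus K$ which equals the distance to $K$ near $K$. At scale $\rho$ we have $\Delta\Re(Bz^{3/2})=O(\rho^{1/2})$, so by interior elliptic estimates \eqref{expansion} may be differentiated any number of times. Put
\[ \zeta=\eps^2\theta,\qquad t=\eps^{4/3}. \]
As $\theta$ has no ordinary zeros, $|\zeta|^2\approx t^3\rho$ and $|\nabla^k\zeta|\lesssim|\zeta|\rho^{-k}$.

Fix a small $c>0$ and then a large $\Lambda_0$. On $M$, let $r$ be the distance to $Q$, and pull $\rho$ back to the tubular neighborhood. Remove from $M$ the set $\{\rho\le\Lambda_0t,\ r\le2c\Lambda_0t\}$. Over $\{\rho>\Lambda_0t\}$, use the chart \eqref{chart} to replace $\{r^2\le|\zeta|\}$ by the exceptional spheres of $\cN_\zeta$. Call the resulting manifold $M^\out$. Its local scale is $r$.

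Let $\chi_1$ be a function of $r^2/|\zeta|$, equal to $0$ for $r^2\le2|\zeta|$ and to $1$ for $r^2\ge3|\zeta|$. Let $\chi_2$ be a function of $r/\rho$, equal to $1$ for $r\le c\rho$ and to $0$ for $r\ge2c\rho$. We pull $\tau_\zeta,\tau_\zeta'$ back by the representative in \eqref{chart}, and define
\[
(\varphi^\out,\psi^\out)=\begin{cases}
\big(\varphi_\zeta+d(\chi_1\beta),\ \psi_\zeta+d(\chi_1\beta')\big),& r\le c\rho,\\[2pt]
\big(\varphi+d(\chi_2(\tau_\zeta-\tau_0)),\ \Theta(\varphi)+d(\chi_2(\tau'_\zeta-\tau'_0))\big),& r^2\ge3|\zeta|.
\end{cases}
\]
The two lines agree on the overlap by \eqref{beta}. These forms are closed, and equal $\varphi$ and $\Theta(\varphi)$ outside $\{r\le2c\rho\}$.

\begin{proposition}\label{outer}
Let $q=t^3\rho^{-1}r^{-2}$, so that $q\lesssim(t/\rho)^{3/2}$. The form $\varphi^\out$ is positive, with bounded geometry at scale $r$. On $\{r\le2c\rho\}$,
\[ \Theta(\varphi^\out)-\psi^\out=O(q),\qquad\varphi^\out=\varphi^\flat_\zeta+O(r^2+q). \]
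On $\{c\rho/2\le r\le2c\rho\}$ we also have $\varphi^\out=\varphi+O(q)$.
\end{proposition}

\begin{proof}
We have $|\nabla\zeta|^2r^{-2}\lesssim q$. Since $\zeta$ varies at scale $\rho\gtrsim r$, homogeneity shows that $\varphi^\flat_\zeta$ has bounded geometry at scale $r$ and that the bounds of Lemma \ref{adiabatic} hold with all derivatives.

Where $r^2\le3|\zeta|$, the terms $a_\zeta$, $a'_\zeta$, $d(\chi_1\beta)$, $d(\chi_1\beta')$ are $O(r^2)$. There $r^2\lesssim t^3\rho r^{-2}\lesssim q$, because $\rho$ is bounded. This gives the estimates in that region.

Now let $r^2\ge3|\zeta|$ and work in the chart. Up to a power of $r$, each of $\varphi^\flat_\zeta,\tau_\zeta,\tau'_\zeta,a_\zeta,a'_\zeta$ is a smooth function of the base point, of $u/r$, and of $(\zeta/r^2,\nabla\zeta/r)$. It is even in the last pair, by invariance under the reflection. Both members of the pair are $O(|\zeta|r^{-2})$, since $r\lesssim\rho$. With $m=t^3\rho r^{-4}$, Taylor's formula gives
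\[ \varphi^\flat_\zeta-\varphi_0^\flat=O(m),\qquad\tau_\zeta-\tau_0,\ \tau'_\zeta-\tau'_0=O(rm),\qquad a_\zeta-a_0,\ a'_\zeta-a'_0=O(r^2m). \]
For $r\ge c\rho/2$ we have $m\lesssim q$, and the estimates follow from the second line of the definition. For $r\le c\rho$, Lemma \ref{adiabatic} gives $\Theta(\varphi^\out)-\psi^\out=G_\zeta+O(q)$, where
\[ G_\zeta=\Theta(\varphi^\flat_\zeta+a_\zeta+d\beta)-\Theta(\varphi^\flat_\zeta)-a'_\zeta-d\beta' . \]
By \eqref{beta}, $G_0=0$. As $a_\zeta+d\beta=O(r^2)$, we get $G_\zeta=G_\zeta-G_0=O(r^2m)=O(q)$.

Positivity and bounded geometry follow by taking first $c$ small and then $\Lambda_0$ large.
\end{proof}

\section{Crossing the Ramification Locus}\label{sec:inner}

\subsection{The Model Fibration}

Apply section \ref{sec:outer} to the flat orbifold $\R_y\times\C_z\times V/\pm1$, with $e^1=dy$, $e^2+ie^3=dz$, $\eps=1$, $\rho=|z|$ and
\[ \zeta_\mdl=\Re\big((2z)^{1/2}dz\big). \]
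Call the resulting outer forms $\varphi_\mdl,\psi_\mdl$. There are no curvature terms and $\beta=\beta'=0$. Hence Proposition \ref{outer} holds without the term $r^2$, although $\rho$ is unbounded.

Since $\mu_2-i\mu_3=\det(u,v)$, the equation $\mu=\pm\zeta_\mdl$ says that $\mu_1=0$ and $\det(u,v)^2=2z$. By Takagi's factorization, the symmetric matrix
\[ S=uu^T+vv^T=\sqrt2\begin{pmatrix}z_1+iz_2&iz_3\\ iz_3&z_1-iz_2\end{pmatrix} \]
identifies $\{\mu_1=0\}/O(2)$ with $X=\C^3$. Taking determinants gives $z=z_1^2+z_2^2+z_3^2$. The chart \eqref{chart} becomes
\begin{equation}\label{chart2}
S=uu^T+2zr^{-4}\,\check u\check u^T,\qquad\check u=(-\bar u_2,\bar u_1),
\end{equation}
which is also a smooth chart across $z=0$. So $\varphi_\mdl,\psi_\mdl$ are $y$-invariant forms on the product of $\R$ with the complement of a compact set in $X$. Put
\[ H=\sum|z_j|^2,\qquad\ell=(H+1)^{1/4},\qquad\varrho=(|z|^2+\ell^2)^{1/2},\qquad X_\sigma=\{\varrho<\sigma\}. \]
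From \eqref{chart2}, $4H=r^4+4|z|^2r^{-4}$ and $N=2\sqrt{H+|z|}$. The local scale on $X$ is $\ell$. It satisfies $\varrho^{1/4}\lesssim\ell\le\varrho$, and $\ell\approx r$ for large $\varrho$. The sets $X_\sigma$ are star-shaped.

K\"ahler reduction at $\mu_1=0$ shows that on $\{z\ne0\}$
\begin{equation}\label{srf}
\varphi_{\zeta_\mdl}=dy\wedge i\partial\bar\partial\Big(\tfrac12|z|^2+\sqrt{H+|z|}\Big)+\Re\Omega,
\end{equation}
where $\Omega=dz\wedge(du_1\wedge du_2+dv_1\wedge dv_2)$. This form is holomorphic on $Y$ and basic for $O(2,\C)$, so it is holomorphic on $X\setminus\{z=0\}$. In the chart \eqref{chart2} it extends over $X\setminus0$. Being homogeneous of degree $3$, it is a constant multiple of $dz_1\wedge dz_2\wedge dz_3$. Evaluating along $z=0$ gives $\Omega=-\sqrt2\,dz_1\wedge dz_2\wedge dz_3$.

We need the following result. The form of the estimate is that of \cite[\S2.2]{li2}, where it is expressed by saying that $\Phi'$ has finite weighted H\"older norms with weights $(-1+\kappa,0)$.

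\begin{theorem}[Li \cite{li1,li2}; see also \cite{cr,sz}]\label{li}
There is a complete K\"ahler metric $\omega=i\partial\bar\partial\Phi$ on $X$ with $\omega^3=\frac32\prod i\,dz_j\wedge d\bar z_j$ and
\[ \Phi=\tfrac12|z|^2+\sqrt{H+\varrho}+\Phi',\qquad|\nabla^k\Phi'|\le C_{k,\kappa}\,\varrho^{-1+\kappa}\ell^{-k} \]
for all $k\ge0$ and $\kappa>0$.
\end{theorem}

The volume normalization matches that of $\Omega$. Hence $\varphi_X=dy\wedge\omega+\Re\Omega$ is a torsion-free $G_2$-structure on $\R\times X$. Let $\psi_X=\Theta(\varphi_X)$ and let $g_X$ be the metric.

The rotation $(z,u)\mapsto(e^{2\pi i/3}z,e^{-\pi i/3}u)$ generates a subgroup $\Z_3\subset SO(4)/\pm1$. It preserves $\pm\zeta_\mdl$, hence $\varphi_\mdl$ and $\psi_\mdl$, and it acts on $X$ by cube roots of unity. It also preserves $\varphi_X$. Indeed, $\Phi'$ and its pullback tend to zero and solve the same Monge--Amp\`ere equation, so they agree by the maximum principle.

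From now on $0<\kappa\le1/8$. Its value will be fixed in section \ref{sec:torsion}.

\begin{lemma}\label{match}
For large $\varrho$, the forms $\varphi_X-\varphi_\mdl$ and $\psi_X-\psi_\mdl$ are $O(\varrho^{-1+\kappa}\ell^{-2})$.
\end{lemma}

\begin{proof}
Where $r\le2c|z|$, we have $|z|\approx\varrho$ and $\varrho-|z|=\ell^2/(\varrho+|z|)$. Thus $\sqrt{H+\varrho}-\sqrt{H+|z|}=O(\varrho^{-1})$. The estimate for $\varphi_X$ follows from \eqref{srf} and Theorem \ref{li}, since $\varphi_\mdl-\varphi_{\zeta_\mdl}=O(q)$ and $q\approx\varrho^{-1}\ell^{-2}$.

Where $r\ge2c|z|$, the form $\varphi_\mdl$ is flat and $\ell\approx\varrho$. By \eqref{chart2}, the complex structure and $\Omega$ differ from those of $\C\times V/\pm1$ by $O(\varrho^{-3})$, and $\Phi=\frac12(|z|^2+r^2)+O(\varrho^{-1+\kappa})$. This gives the estimate there.

For $\psi_X$, apply $\Theta$ and use Proposition \ref{outer}.
\end{proof}

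In particular, integrating first over the fibers of $z$ gives
\begin{equation}\label{volume}
\int_{\{\sigma<\varrho<2\sigma\}\subset X}\varrho^{-2}\ell^{-4}\lesssim\log\sigma\qquad(\sigma\ge2).
\end{equation}

\subsection{A Poincar\'e Inequality}

For a bounded Lipschitz domain $U$ in a Riemannian manifold, let $\Pc_p(U)$ be the least constant such that every exact $L^2$ $p$-form $\alpha$ on $U$ has a primitive $\eta$ with $\|\eta\|\le\Pc_p(U)\|\alpha\|$. It is finite, and it changes by a bounded factor under bi-Lipschitz maps. It does not increase under finite isometric quotients, by averaging. The number $(\max_p\Pc_p)^{-2}$ is the first positive eigenvalue of the Hodge Laplacian with absolute boundary conditions. Hence $\max_p\Pc_p$ of a product is the larger of the values for the two factors.

\begin{proposition}\label{poincare}
Let $\sigma\ge2$, and let $\cA\subset X$ be $\{\sigma<\varrho<2\sigma\}$ or $\{\sigma<\varrho<4\sigma\}$. Then
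\[ \Pc_p(\cA)\lesssim\sigma\quad(p=2,3,4),\qquad\Pc_p(X_\sigma)\lesssim\sigma\quad(p=3,4). \]
\end{proposition}

\begin{proof}
We may assume that $\sigma$ is large. We patch primitives by a Mayer--Vietoris argument, as in \cite{mcgowan}.

\emph{Step 1: chains.} Let $U=U_0\cup\dots\cup U_n$, where only consecutive pieces meet, and let $s_j=2^js_0$. Suppose that $U_j'=U_j\cap U_{j+1}$ carries a cutoff $\chi_j$, passing from $0$ on the side of $U_j$ to $1$ on the side of $U_{j+1}$, with $|d\chi_j|\lesssim s_j^{-1}$. Suppose also that
\[ \Pc_p(U_j)\lesssim s_j,\qquad\Pc_{p-1}(U'_j)\lesssim s_j,\qquad H^{p-1}(U'_j;\R)=0. \]
Then $\Pc_p(U)\lesssim s_n$. To see this, take primitives $\eta_j$ of least norm on $U_j$, and write $\eta_j-\eta_{j+1}=d\xi_j$ on $U_j'$ with $\|\xi_j\|\lesssim s_j^2\|\alpha\|_{U_j\cup U_{j+1}}$. The forms $\eta_j-d(\chi_j\xi_j)$ on the overlaps join the $\eta_j$ into a primitive with the required bound.

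\emph{Step 2: Eguchi--Hanson balls.} Let $Z_\sigma=\{r<\sigma\}$ in the fiber $\{z=\sigma\}$ with its Eguchi--Hanson metric. Its exceptional sphere has size $\approx\sigma^{1/4}$. We claim that $\Pc_p(Z_\sigma)\lesssim\sigma$ for all $p$. For $p=1$ and $p=4$ these are the scalar Neumann and Dirichlet Poincar\'e inequalities on large balls of an ALE space. For $p=2,3$, apply Step 1 to a core and dyadic shells. The shells are uniformly bi-Lipschitz to flat ones, and $H^1(\R P^3;\R)=H^2(\R P^3;\R)=0$.

\emph{Step 3: annuli.} Write $\cA=W\cup W'$, where $W=\cA\cap\{\ell<2|z|\}$ and $W'=\cA\cap\{\ell>|z|\}$. By Lemma \ref{match}, the metric on $W$ is uniformly equivalent to $|dz|^2$ plus the metric of $\cV$. Scalar multiplication $(m,S)\mapsto mS$ identifies $\{z\neq0\}$ with $(\C^*\times\{z=\sigma\})/\pm1$. On $W$ we have $|m|\approx1$, and $m$ acts between the fibers by a homothety of ratio $|m|^{1/2}$. The generators of this action have vertical parts $\lesssim\sigma$ and $dz$-parts $\approx\sigma$. So the metric is uniformly equivalent to the product of $\sigma^2|dm|^2$ and the fiber metric. Replacing the coordinate $\sigma|m|$ by $\varrho$, and stretching the fiber radially where $r\approx\sigma$, we see that $W$ is uniformly bi-Lipschitz to the quotient by $\pm1$ of the product of $Z_\sigma$ and a planar annulus of size $\sigma$. By Step 2, $\Pc_p(W)\lesssim\sigma$.

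Now shrink the metric by the factor $\sigma$. Then $W'$ and $W\cap W'$ are uniformly bi-Lipschitz to fixed flat domains, homotopy equivalent to $\R P^3$ and $S^1\times\R P^3$. Let $\alpha$ be an exact $p$-form on $\cA$, with primitives $\eta$ on $W$ and $\eta'$ on $W'$ of norm $\lesssim\|\alpha\|$. The class of $\eta-\eta'$ in $H^{p-1}(W\cap W')$ has size $\lesssim\|\alpha\|$. For $p=3$ this group is zero. For $p=2$ it is spanned by $d\arg z$, which is closed and of bounded norm on $W$. For $p=4$ it is spanned by the volume form of $\R P^3$, which is closed and of bounded norm on $W'$. After correcting $\eta$ or $\eta'$, we therefore have $\eta-\eta'=d\xi$ with $\|\xi\|\lesssim\|\alpha\|$. Patching as in Step 1, with a cutoff in $\ell/|z|$, proves the first assertion.

\emph{Step 4: balls.} Apply Step 1 to a core and dyadic annuli in $X_\sigma$. The overlaps are homotopy equivalent to $S^5$, so the hypotheses hold for $p=3,4$ by Step 3.
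\end{proof}

A first use of this inequality is to interpolate between the two models.

\begin{lemma}\label{glued}
For large $\Lambda$ there are closed forms $\varphi^\Lambda,\psi^\Lambda$ on $\R\times X$, invariant under $\R\times\Z_3$, which equal $\varphi_X,\psi_X$ for $\varrho\le\Lambda$ and $\varphi_\mdl,\psi_\mdl$ for $\varrho\ge2\Lambda$. On $\cA=\{\Lambda<\varrho<2\Lambda\}$, the forms $\varphi^\Lambda-\varphi_X$ and $\psi^\Lambda-\psi_X$ are $O(\Lambda^{-1/2})$ and have $L^2(\cA)$-norm $\lesssim\Lambda^{2\kappa}$.
\end{lemma}

\begin{proof}
Each of $\varphi_\mdl-\varphi_X$ and $\psi_\mdl-\psi_X$ has the form $\alpha+dy\wedge\alpha'$, where $\alpha,\alpha'$ are closed forms on $\cA$ of degree $2$, $3$ or $4$. They are exact, and have norm $\lesssim\Lambda^{2\kappa}$ by Lemma \ref{match} and \eqref{volume}. Their primitives $\eta,\eta'$ of least norm are co-closed and $\Z_3$-invariant, and have norm $\lesssim\Lambda^{1+2\kappa}$ by Proposition \ref{poincare}.

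Let $\chi$ be a function of $\varrho/\Lambda$ passing from $0$ to $1$ in the interior of $\cA$. Add $d(\chi(\eta-dy\wedge\eta'))$ to $\varphi_X$, respectively $\psi_X$. The $L^2$ bound holds because $d\chi=O(\Lambda^{-1})$. On the support of $d\chi$, elliptic estimates for $d+d^*$ at scale $\ell$ give
\[ \eta,\ \eta'=O(\ell^{-3}\Lambda^{1+2\kappa}+\Lambda^{-1+\kappa}\ell^{-1}). \]
Since $\ell\gtrsim\Lambda^{1/4}$ and $\kappa\le1/8$, this is $O(\Lambda^{1/2})$. The pointwise bound follows.
\end{proof}

\subsection{Closed \texorpdfstring{$G_2$}{G2}-Structures on \texorpdfstring{$M_\theta$}{the Smoothing}}

Let $y$ be arc length on a component of $K$. Along its universal cover, choose adapted frames with $e_1=\partial_y$ in which $B$ is real and positive. Two such frames differ by an element of $\Z_3\times SU(2)/\pm1$, where $SU(2)$ acts on $V$ fixing the $\omega_i$. As $SU(2)$ is connected, we may assume that one circuit of the component changes the frame by a fixed element of $\Z_3$. Extend the frames by radial parallel transport in $Q$. In these frames, at scale $\rho$,
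\[ \theta=b(y)\zeta_\mdl(z)+O(\rho^{3/2}),\qquad b>0. \]

We mark the coordinates of the model by tildes. Put
\[ t_y=(\eps^2b(y))^{2/3}\approx t,\qquad d\til y=dy/t_y,\qquad\til z=z/t_y, \]
so that $\eps^2b\,\zeta_\mdl(z)=t_y^2\zeta_\mdl(\til z)$. Let $r_0>0$ be small and $\sigma_1=r_0/t$. The \emph{tube} of the component is the quotient of $\R_{\til y}\times X_{\sigma_1}$ by the deck transformation, which translates $\til y$ by $\approx1/t$ and acts on $X$ through $\Z_3$.

The group generated by positive scalars and by the exponentials of the $J_i$ acts conformally on $V$, and acts on $\mu$ by dilations and rotations. Let $k$ be the element near the identity that takes $t_y^2\zeta_\mdl(\til z)$ to $\zeta$ by a dilation and the shortest rotation. It is single-valued, and $\log k=O(\rho)$ at scale $\rho$. Define a map $\jmath$, covering $(\til y,\til z)\mapsto(y,z)$, by
\[ [\til w]\mapsto[t_yk\til w]\quad\text{for }\til r\le c|\til z|,\qquad
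\til u\mapsto t_y\exp\big(\chi_2(\til r/|\til z|)\log k\big)\til u\quad\text{in the chart}. \]
The formulas agree where both apply, because $k$ is conformal.

\begin{lemma}\label{jlemma}
For $r_0$ small and a large constant $\Lambda_1$, the map $\jmath$ embeds the part $\{\varrho\ge\Lambda_1\}$ of the tube in $M^\out$, and the metric $g^\out$ of $\varphi^\out$ satisfies
\[ |t_y^{-2}\jmath^*g^\out-g_X|\lesssim r_0+\varrho^{-1}. \]
Where $\varrho$ is bounded, $t_y^{-3}\jmath^*\varphi^\out\to\varphi_\mdl$ and $t_y^{-4}\jmath^*\psi^\out\to\psi_\mdl$ in $C^\infty$ as $\eps\to0$, uniformly in $\til y$.
\end{lemma}

\begin{proof}
The connection forms, $d\log t_y$ and the derivative of $\chi_2\log k$ are bounded in the unscaled metric, while $\rho+r\lesssim r_0$. So each formula for $\jmath$ is a homothety of ratio $t_y$ up to a relative error $\lesssim r_0$. For the first formula this refers to the metrics of the bundles with fiber $\cC$. For the second it refers to the flat metric and the orbifold metric. By Proposition \ref{outer} and Lemma \ref{match}, these reference metrics approximate $g_X$ and $g^\out$ to within $r_0^2+\varrho^{-1}$, on $\{\til r\le c|\til z|\}$ and $\{\til r\ge c|\til z|\}$ respectively. The map is injective since it covers an injective map and is $C^1$-close to a homothety on each fiber.

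For the last statement, magnify by $t_{y_0}^{-1}$ around a point $y_0\in K$. On bounded sets the metric and the connection converge to the flat ones, $\beta$ and $\beta'$ tend to zero, and $t_y/t_{y_0}\to1$. On the support of $\chi_2$, where $|\til z|\gtrsim1$, we have $k\to1$ and the rescaled $\zeta$ tends to $\zeta_\mdl$. The cutoffs are scale invariant, so the outer forms converge.
\end{proof}

We define $M_\theta$ by discarding the parts of $M^\out$ enclosed by the hypersurfaces $\jmath\{\varrho=\Lambda_1\}$ and attaching the tubes by $\jmath$. This is a compact smooth manifold. It varies smoothly with $\eps$, so its diffeomorphism type is independent of $\eps$. We extend the local scale $r$ by $r=t$ on $\{\varrho<\Lambda_1\}$. Then $r\approx t\ell$ on the tubes.

\begin{proposition}\label{closed}
For $\Lambda$ large and $\eps<\eps_0(\Lambda)$ there are closed forms $\varphi_\eps,\psi_\eps$ on $M_\theta$ such that:
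\begin{enumerate}
\item Outside the parts $\{\varrho\le4\Lambda\}$ of the tubes, they equal $\varphi^\out,\psi^\out$.
\item On $\{\varrho\le4\Lambda\}$, $t_y^{-3}\varphi_\eps\to\varphi^\Lambda$ and $t_y^{-4}\psi_\eps\to\psi^\Lambda$ in $C^\infty$ as $\eps\to0$, uniformly in $\til y$.
\item $\varphi_\eps$ is positive, with bounded geometry at scale $r$. On the tubes its metric satisfies $|t_y^{-2}g_\eps-g_X|\lesssim r_0+\Lambda^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an $\R\times\Z_3$-invariant primitive $\eta$ of $\varphi^\Lambda$ on $\R\times X$. The form $d(t_y^3\eta)$ is closed on the tube. After division by $t_y^3$ it converges to $\varphi^\Lambda$, because $d\log t_y=O(t)\,d\til y$. On $\{3\Lambda\le\varrho\le4\Lambda\}$, write
\[ \jmath^*\varphi^\out-d(t_y^3\eta)=\alpha+d\til y\wedge\alpha' . \]
This form is closed, and is $o(t^3)$ in every $C^k$ by Lemma \ref{jlemma}. On the fixed compact annulus in $X$, choose a continuous $\Z_3$-equivariant linear operator $L$ giving primitives of closed forms of degrees $2,3,4$. Then
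\[ L\alpha-d\til y\wedge L(\alpha'-\partial_{\til y}L\alpha) \]
is a primitive of $\alpha+d\til y\wedge\alpha'$, and it is again $o(t^3)$. Cutting it off joins $d(t_y^3\eta)$ to $\jmath^*\varphi^\out$. The same argument with $t_y^4$ gives $\psi_\eps$. Part 3 follows from Proposition \ref{outer} and Lemmas \ref{match}, \ref{glued} and \ref{jlemma}.
\end{proof}

\section{Removing the Torsion}\label{sec:torsion}

\subsection{Energy Decay on the Model}

A \emph{box} of size $\sigma\ge2$ is a set $D_\sigma=(y_0-\sigma,y_0+\sigma)\times X_\sigma$ in $\R\times X$. Boxes appearing in the same formula have the same center.

\begin{proposition}\label{decay}
There is $\delta\in(0,\frac12]$ such that every closed and co-closed $L^2$ three-form $\gamma$ on $(D_\sigma,g_X)$ satisfies
\[ \int_{D_s}|\gamma|^2\lesssim(s/\sigma)^{1+2\delta}\int_{D_\sigma}|\gamma|^2\qquad(2\le s\le\sigma). \]
\end{proposition}

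\begin{proof}
Let $I=\int_{D_\sigma}|\gamma|^2$. We may assume $s\le\sigma/4$. On a product, a compactly supported form $\alpha$ satisfies $\|\partial_y\alpha\|\le\|(d+d^*)\alpha\|$. We apply this to cutoffs of $\gamma$ and of $\partial_y\gamma$, which is also closed and co-closed. Since $|d\varrho|\lesssim1$, we get $\int_{D_{\sigma/2}}|\partial_y^k\gamma|^2\lesssim\sigma^{-2k}I$ for $k=1,2$. The Sobolev inequality in $y$ then gives, on each slice of $D_{\sigma/2}$,
\begin{equation}\label{slice}
\int_{X_{\sigma/2}}|\gamma|^2\lesssim I/\sigma,\qquad\int_{X_{\sigma/2}}|\partial_y\gamma|^2\lesssim I/\sigma^3 .
\end{equation}

Write $\gamma=\alpha_3+dy\wedge*_X\alpha_4$, with $\alpha_p$ a $p$-form on $X$. The equations for $\gamma$ imply that each $\alpha_p$ is closed on the slices and that $|d_X^*\alpha_p|\le|\partial_y\gamma|$. Fix a slice, let $\alpha$ be either form, and put $e(s)=\int_{X_s}|\alpha|^2$. We use Widman's hole-filling argument \cite{giaquinta}. By Proposition \ref{poincare}, $\alpha=d\eta$ on $X_{2s}$ with $\|\eta\|\lesssim s\,e(2s)^{1/2}$. Let $\chi$ be a cutoff supported in $X_{2s}$ and equal to $1$ on $X_s$. Then
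\begin{align*}
e(s)\le\int\chi|\alpha|^2&=\int\chi\langle\eta,d^*\alpha\rangle-\int\langle d\chi\wedge\eta,\alpha\rangle\\
&\le\tfrac12e(2s)+C\big(e(2s)-e(s)\big)+Cs^2I/\sigma^3 .
\end{align*}
Hence $e(s)\le\vartheta e(2s)+s^2I/\sigma^3$ with $\vartheta=(C+\frac12)/(C+1)<1$. Choose $\delta\le\frac12$ with $\vartheta<2^{-2\delta}$. Iterating from \eqref{slice} gives $e(s)\lesssim(s/\sigma)^{2\delta}I/\sigma$. It remains to integrate over $|y-y_0|<s$.
\end{proof}

We fix this $\delta$, which depends only on $(X,\omega)$, and take $\kappa=\delta/8$.

\subsection{A Uniform Bound for the Hodge Projection}

For $r_0$ small, boxes of size $\sigma\le\sigma_1$ embed in the tubes. For a three-form $\gamma$ on $(M_\theta,g_\eps)$ define
\[ [\gamma]^2=t^{\delta-6}\int_{M_\theta}|\gamma|^2+\sup_{D_\sigma}\ t^{-7}\sigma^{-1-\delta}\int_{D_\sigma}|\gamma|^2, \]
where the supremum is over all boxes in the tubes with $2\le\sigma\le\sigma_1$. Let $\|\gamma\|_{\mathrm H}$ be the $C^{1,1/2}$-norm at scale $r$. That is, it is the supremum over $x$ of the sum of $|\gamma|$, $r|\nabla\gamma|$, and $r^{3/2}$ times the H\"older seminorm of $\nabla\gamma$ on the coordinate ball around $x$. Put
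\[ \|\gamma\|_*=\|\gamma\|_{\mathrm H}+[\gamma]. \]
Let $\Pi$ be the $L^2$-orthogonal projection onto exact three-forms.

\begin{proposition}\label{projection}
Fix $r_0$ sufficiently small. For $\Lambda$ large and $\eps<\eps_0(\Lambda)$, we have $\|\Pi\alpha\|_*\lesssim\|\alpha\|_*$ for all $\alpha\in C^{1,1/2}$.
\end{proposition}

\begin{proof}
Let $\gamma=\Pi\alpha$. Then $d\gamma=0$, $d^*\gamma=d^*\alpha$ and $\|\gamma\|_{L^2}\le\|\alpha\|_{L^2}$. This bounds the first term of $[\gamma]$, and the contribution of boxes of size $\sigma_1=r_0/t$.

For smaller boxes we use Campanato's comparison argument \cite{giaquinta}. Fix a center and magnify by the value of $t_y^{-1}$ there. By Proposition \ref{closed}, the metric on $D_{\sigma_1}$ is then within $\upsilon\lesssim r_0+\Lambda^{-1/2}$ of $g_X$. Let $e(\sigma)$ be the $g_X$-energy of $\gamma$ on $D_\sigma$. Let $\gamma'$ be the $g_X$-orthogonal projection of $\gamma|_{D_\sigma}$ onto the closure of $d\Omega^2_c(D_\sigma)$. Since $\gamma-\alpha$ is $g_\eps$-orthogonal to $\gamma'$, we have on $D_\sigma$
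\[ \|\gamma'\|^2=\langle\gamma,\gamma'\rangle_{g_X}\lesssim\big(\upsilon\|\gamma\|+\|\alpha\|\big)\|\gamma'\|. \]
The form $\gamma-\gamma'$ is closed and $g_X$-co-closed, with energy at most $e(\sigma)$. By Proposition \ref{decay},
\[ e(s)\le C\big((s/\sigma)^{1+2\delta}+\upsilon^2\big)e(\sigma)+C\sigma^{1+\delta}[\alpha]^2\qquad(2\le s\le\sigma\le\sigma_1), \]
with $C$ independent of $r_0$. Choose $\vartheta\in(0,1)$ with $4C\vartheta^\delta\le1$. Take $r_0$ small and $\Lambda$ large, so that $\upsilon^2\le\vartheta^{1+2\delta}$. Then $\hat e(\sigma)=\sigma^{-1-\delta}e(\sigma)$ satisfies $\hat e(\vartheta\sigma)\le\frac12\hat e(\sigma)+C'[\alpha]^2$. Iterating from $\sigma_1$ gives $[\gamma]\lesssim[\alpha]$.

Next let $U_x$ be the ball around $x$ whose radius is a small fixed multiple of $r(x)$. We claim that
\begin{equation}\label{local}
r(x)^{-7}\int_{U_x}|\gamma|^2\lesssim[\gamma]^2 .
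\end{equation}
If $x$ lies in a tube and $\varrho(x)\le\sigma_1/4$, then $U_x$ lies in a box of size $2\varrho(x)$, and $r\gtrsim t\varrho^{1/4}$. So the left side is $\lesssim\varrho^{\delta-3/4}[\gamma]^2$. At all other points $r\gtrsim\eps=t^{3/4}$, and the left side is $\lesssim t^{3/4-\delta}[\gamma]^2$. As $\delta\le\frac12$, the claim follows.

Finally, \eqref{local} and the interior Schauder estimate for $(d+d^*)\gamma=d^*\alpha$ on the balls $U_x$ give $\|\gamma\|_{\mathrm H}\lesssim[\gamma]+\|\alpha\|_{\mathrm H}$.
\end{proof}

\subsection{Proof of the Main Theorem}

Let $E=\varphi_\eps-*\psi_\eps=*(\Theta(\varphi_\eps)-\psi_\eps)$. Since $\psi_\eps$ is closed, $d^*E=d^*\varphi_\eps$. Below, $o(1)$ refers to $\eps\to0$ with $\Lambda$ fixed.

\begin{lemma}\label{error}
$\|E\|_*\lesssim\Lambda^{-\delta/4}+o(1)$.
\end{lemma}

\begin{proof}
We use Propositions \ref{outer} and \ref{closed} and Lemma \ref{glued}. On the tubes, up to a term $o(1)$ supported in $\{\varrho\le4\Lambda\}$, the form $E$ vanishes for $\varrho\le\Lambda$. It is $O(\Lambda^{-1/2})$ for $\Lambda\le\varrho\le2\Lambda$, and $O(\varrho^{-1}\ell^{-2})$ for $\varrho\ge2\Lambda$. Outside the tubes it is $O(t^3r^{-2})$, and there $r\gtrsim\eps$. Thus $\|E\|_{\mathrm H}\lesssim\Lambda^{-1/2}+o(1)$.

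For boxes with $\sigma\le\Lambda$ the contribution to $[E]$ is $o(1)$. For $\sigma\ge\Lambda$, Lemma \ref{glued} and \eqref{volume} give
\[ t^{-7}\sigma^{-1-\delta}\int_{D_\sigma}|E|^2\lesssim\sigma^{-\delta}\big(\Lambda^{4\kappa}+\log^2\sigma+o(1)\big)\lesssim\Lambda^{-\delta/2}+o(1). \]
The same bounds give $\int_{M_\theta}|E|^2\lesssim t^6(\Lambda^{4\kappa}+\log^2t)$. So the first term of $[E]^2$ is $o(1)$.
\end{proof}

We need Joyce's elliptic form of the torsion-free equation. For a positive form $\phi$ and a small three-form $\gamma$, let $F(\gamma)$ be defined by
\[ \Theta(\phi+\gamma)=*\phi+*\big(\tfrac43\pi_1\gamma+\pi_7\gamma-\pi_{27}\gamma\big)-F(\gamma). \]
It is a smooth pointwise function vanishing to second order at $\gamma=0$ \cite[\S10.3]{joyce}. Define the function $f_\gamma$ by $f_\gamma\phi=\frac73\pi_1\gamma$.

\begin{theorem}[Joyce {\cite[Theorem 10.3.7]{joyce}}]\label{joyce}
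There is a universal $\epsilon_1>0$ with the following property. Let $\phi$ be a closed $G_2$-structure on a compact $7$-manifold, $E$ a three-form with $d^*E=d^*\phi$, and $\eta$ a two-form. Suppose that $|E|,|d\eta|\le\epsilon_1$ and
\begin{equation}\label{joyceeq}
(dd^*+d^*d)\eta=d^*E+d^*(f_{d\eta}E)+*dF(d\eta).
\end{equation}
Then $\phi+d\eta$ is torsion-free.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Take $\phi=\varphi_\eps$ and consider the map
\[ T(\gamma)=\Pi\big(E+f_\gamma E-*F(\gamma)\big) \]
on $C^{1,1/2}$ three-forms. Multiplication by a tensor is bounded for $\|\cdot\|_*$ by the norm $\|\cdot\|_{\mathrm H}$ of that tensor. So for small $\gamma,\gamma'$, Proposition \ref{projection} gives
\[ \|T(0)\|_*\lesssim\|E\|_*,\qquad\|T(\gamma)-T(\gamma')\|_*\lesssim\big(\|E\|_*+\|\gamma\|_*+\|\gamma'\|_*\big)\|\gamma-\gamma'\|_* . \]
By Lemma \ref{error}, for $\Lambda$ large and $\eps$ small $T$ is a contraction of a small ball. Its fixed point satisfies $\|\gamma\|_*\lesssim\|E\|_*$. Write $\gamma=d\eta$ with $\eta\in C^{2,1/2}$ and $d^*\eta=0$. Applying $d^*$ to $\gamma=T(\gamma)$ gives \eqref{joyceeq}. This equation is quasilinear and elliptic, as $E$ and $\gamma$ are small, so $\eta$ is smooth. By Theorem \ref{joyce}, $\til\varphi_\eps=\varphi_\eps+\gamma$ is torsion-free.

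\emph{Parts 2 and 3.} Let $\Lambda$ tend to infinity sufficiently slowly as $\eps\to0$. Then $\|\til\varphi_\eps-\varphi_\eps\|_{\mathrm H}\to0$. Part 3 and the convergence on compact subsets of $M\setminus Q$ now follow from the construction of $\varphi_\eps$.

For the Gromov--Hausdorff statement, note that for fixed small $s$ and small $\eps$, every point of $M_\theta$ is within distance $\lesssim s$ of $\{r\ge s\}$. Paths in $M$ can be moved off $Q$, which bounds the limiting distances from above. Conversely, a $1$-Lipschitz function on $M$ is uniformly close to an almost $1$-Lipschitz function that is pulled back from $Q$ near $Q$ and from $K$ near $K$. Such a function defines an almost $1$-Lipschitz function on $M_\theta$, by Propositions \ref{outer} and \ref{closed} applied on arbitrarily thin neighborhoods. This bounds the distances from below.

\emph{Part 1.} Collapse each exceptional sphere to a point, including those in $\{H=|z|\}$ inside the tubes. Replacing $r$ by $(r^4-|\zeta|^2)^{1/4}$ in the charts near $Q$ shows that the quotient is homeomorphic to $M$, since $\jmath$ is isotopic to a rescaling. This defines $\pi$. Small neighborhoods of points of $Q$ have preimages homotopy equivalent to $S^2$ or to a point. Hence $\pi$ induces an isomorphism of fundamental groups. The statement about holonomy is \cite[Proposition 10.2.2]{joyce}.

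The group $H^2(\EH_\zeta;\R)$ is spanned by $[dA]$, which is odd under the reflection. So the only nonzero higher direct image of $\R$ is $R^2\pi_*\R$, the extension by zero of $\cI$ from $Q\setminus K$. Its cohomology is the anti-invariant part $H^*(\til Q)^-$. The map $\pi^*$ is injective, because $\pi$ has degree one and $M$ satisfies Poincar\'e duality over $\R$. The Leray spectral sequence therefore gives $H^k(M_\theta)\cong H^k(M)\oplus H^{k-2}(\til Q)^-$.
\end{proof}

\section{Isolated Zeros and an Example}\label{sec:ex}

An ordinary zero of $\theta$ is expected to produce a conical singularity \cite[\S8]{jk}, \cite[\S7]{barbosa}. The following result, from a recent preprint, allows us to avoid it. It is used only for Corollary \ref{cor}.

\begin{theorem}[Yan {\cite[Theorem 1.3 and \S4.3]{yan2}}]\label{yan}
On a closed oriented Riemannian three-manifold, let $\theta$ be a nondegenerate $\Z_2$-harmonic one-form, possibly with empty branch locus, whose ordinary zeros are all regular. Then $\theta$ is a limit of nondegenerate $\Z_2$-harmonic one-forms without ordinary zeros.
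\end{theorem}

The new forms are obtained by gluing in, at each zero, a model from \cite{yan1} that is branched along an ellipse.

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{yan} on each component of $Q$ that contains ordinary zeros. Then apply Theorem \ref{main} to one of the resulting forms.
\end{proof}

\begin{example}
We use an orbifold from \cite[\S7]{jk}. Let $\Sigma$ be the K3 surface $w^2=p_0^6+p_1^6+p_2^6$, a double cover of $\C P^2$ branched along a curve $C$ of genus $10$. Give it the Ricci-flat metric in the hyperplane class. The covering involution $\alpha$ and complex conjugation $\beta$ act on a suitable hyperk\"ahler triple with signs $(+,-,-)$ and $(-,+,-)$. Let them act on $T^3=\R^3/\Z^3$ by
\[ \alpha(x)=(x_1,-x_2,-x_3),\qquad\beta(x)=(-x_1,x_2,\tfrac12-x_3). \]
Then $M=(T^3\times\Sigma)/\langle\alpha,\beta\rangle$ is a simply connected torsion-free $G_2$-orbifold with $(b^2,b^3)=(0,23)$. Its singular set consists of two copies of $S^1\times C$ and two copies of $S^1\times S^2$, with product metrics. Taking the parallel form along $S^1$ on every component gives the resolution of \cite{jk}, with $(b^2,b^3)=(4,67)$.

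On a copy of $S^1\times C$ we may instead take $\theta=\Re\sqrt{\mathfrak q}$, where $\mathfrak q$ is a holomorphic quadratic differential on $C$ with simple zeros. This form is nondegenerate, is branched along $36$ circles, and has no ordinary zeros. Its cameral cover is the product of $S^1$ with a curve of genus $37$. So the component contributes $(0,54)$ to $(b^2,b^3)$ in place of $(1,21)$. Making this choice on one or both copies, Theorem \ref{main} gives simply connected manifolds with holonomy $G_2$ and
\[ (b^2,b^3)=(3,100)\quad\text{and}\quad(2,133), \]
which degenerate to the same orbifold $M$. We do not claim that these diffeomorphism types are new.
\end{example}

\section{Future Directions}\label{sec:future}

\begin{enumerate}
\item \textbf{Higher rank:} We expect Theorem \ref{main} to hold for simply ramified cameral covers of any ADE type, with the same model at the link. A proof along our lines needs a version of Lemma \ref{xi} that is uniform near the walls of Kronheimer's family. It also needs a version of Proposition \ref{poincare} across the scale of the spheres that do not vanish. We have not proved either.

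\item \textbf{Coassociative fibers:} The form $\varphi_\zeta$ vanishes on the Eguchi--Hanson fibers, and $\varphi_X$ vanishes on the fibers of $(y,z)$. It remains to deform these fibers, including the nodal ones, to a coassociative fibration for $\til\varphi_\eps$ near the exceptional set.

\item \textbf{Conical singularities:} In Corollary \ref{cor} the ellipses are fixed before $\eps$ tends to zero. Shrinking them with $\eps$ fixed should lead to the conically singular spaces predicted in \cite{jk}. Our estimates do not reach that regime.
\end{enumerate}

\end{document}
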